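\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\Y}{\mathcal Y}
\newcommand{\W}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vac}{\mathbf 1}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\len}{length}

\title[The tensor category of $C_1$-cofinite modules]{The tensor category of $C_1$-cofinite modules: finite length, rigidity and $W$-algebras}
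\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a simple self-contragredient $\Z_{\ge0}$-graded vertex operator algebra, and let $\cC$ be its category of grading-restricted $C_1$-cofinite generalized modules. With no further assumption on $V$, we prove that every $M$ in $\cC$ satisfies
\[
\len M\le \dim M/C_1(M).
\]
We then show that $\cC$ is closed under submodules and contragredients, and is an abelian ribbon category, as soon as its \emph{simple} objects have $C_1$-cofinite contragredients. This condition is also necessary for rigidity. We verify it for the simple $W$-algebra $\W_k(\g,f)$ for every simple Lie algebra $\g$, every even nilpotent element $f$ and every non-critical level $k$.
\end{abstract}

\maketitle

\section{Introduction}

$C_1$-cofinite modules were introduced by Nahm \cite{N}, under the name quasi-rational, as a class on which fusion should be finite even when the chiral algebra is not rational. Their correlation functions satisfy differential equations with regular singularities \cite{H1}, and their fusion products are again $C_1$-cofinite \cite{Miy}. Huang \cite{H2} has shown that they form a braided monoidal category $\cC$ for every vertex operator algebra $V$.

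Much less is known about the objects of $\cC$ themselves. Quotients of a $C_1$-cofinite module are $C_1$-cofinite, but for submodules and contragredients this is unclear. Thus $\cC$ is not known to be abelian in general, and McRae and Negron \cite{MN} have developed a theory of cocompletions that avoids this assumption. Creutzig and Yang conjectured that $C_1$-cofiniteness is equivalent to finite length when all irreducible ordinary modules are $C_1$-cofinite \cite[Conjecture 3.3.1]{CY}.

These questions have mostly been treated one algebra at a time. This was done for the Virasoro algebra in \cite{CJORY}, for the Heisenberg orbifold $M(1)^+$ in \cite{ALY}, and for $W(2,2)$ by Adamovi\'c, Peng, Radobolja and Yang \cite{APRY}. Simply laced $W$-algebras at irrational levels were studied in \cite{CDN}. Such proofs use detailed information on Verma modules or extensions, for instance the subsingular vectors in \cite{APRY}. The closest general results are due to McRae. If the \emph{whole} category $\cC$ is closed under contragredients, then it is abelian and locally finite \cite{Mc1}, and it is rigid when $V$ is also simple and self-contragredient \cite{Mc2}. To apply these results, one has to control all $C_1$-cofinite modules, including the non-semisimple ones.

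In this paper $V$ is any simple self-contragredient $\Z_{\ge0}$-graded vertex operator algebra. It need not be finitely generated. We first prove that every $C_1$-cofinite module $M$ has finite length, bounded by $\dim M/C_1(M)$ (Theorem \ref{thm:length}). This gives the conjecture of Creutzig and Yang for such $V$. We then reduce the remaining questions to simple modules (Theorem \ref{thm:main}). If the simple objects of $\cC$ have $C_1$-cofinite contragredients, then $\cC$ is exactly the category of finite length modules with $C_1$-cofinite composition factors, and it is an abelian ribbon category. Conversely, rigidity of $\cC$ forces this condition.

The condition can be checked in Zhu's algebra, without classifying any modules. For $W(2,2)$ it holds because both generators have even weight. We prove that it holds for the simple $W$-algebras $\W_k(\g,f)$ with $f$ even, at all non-critical levels (Theorem \ref{thm:W}). These include the principal $W$-algebras of all types, and all $W$-algebras of distinguished nilpotent elements.

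The length bound comes from the action of the braid group on $M^{\boxtimes n}$. Nahm's inequality bounds the irreducible braid group representations that occur in this module, while a long chain of submodules of $M$ produces large induced representations. A similar use of a filtration appears in Deligne's work on symmetric tensor categories \cite{De}. Here we have neither duals nor exactness of $\boxtimes$. We replace them by a non-vanishing theorem for fusion products, whose proof uses the reduction of correlation functions going back to \cite{N,H1}. Our treatment of submodules starts from a linear relation among $n!$ braids, an idea of Etingof and Penneys \cite{EP} which we use in the form given in \cite{Mc2}. We turn such a relation into a morphism whose image is a prescribed kernel.

We do not know whether the condition on simple objects holds for every simple self-contragredient $V$. We also do not treat $W$-algebras with half-integer weights.

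Section 2 collects the facts about $\cC$ that we use. The non-vanishing theorem is proved in Section 3 and the length bound in Section 4. Section 5 deals with submodules and rigidity, and Section 6 contains the applications.

\section{The category $\cC$}

Unless stated otherwise, $V=\bigoplus_{n\ge0}V_{(n)}$ is a simple vertex operator algebra with $V\cong V'$. We write $Y(v,x)=\sum_n v_nx^{-n-1}$ and $V_+=\bigoplus_{n>0}V_{(n)}$. A \emph{module} is a grading-restricted generalized $V$-module, and intertwining operators may be logarithmic. A vector is \emph{homogeneous} if it lies in a generalized $L(0)$-eigenspace $M_{[h]}$.

\begin{definition}
For a module $M$, put
\[
C_1(M)=\operatorname{span}\{v_{-1}m\mid v\in V_+,\ m\in M\},\qquad d(M)=\dim M/C_1(M).
\]
Let $\cC$ be the category of modules with $d(M)<\infty$.
\end{definition}

The category $\cC$ is closed under quotients and extensions, and $V/C_1(V)\cong V_{(0)}$. An object $M$ of $\cC$ is generated by any graded complement of $C_1(M)$, so its weights lie in finitely many cosets of $\Z$. The \emph{level} $|m|\in\Z_{\ge0}$ of a homogeneous vector is its weight minus the lowest weight of $M$ in the same coset. Each level is finite-dimensional, and $v_n$ raises the level by $\wt v-n-1$. We use the same convention for $M'$.

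\begin{theorem}[\cite{H2,Miy,N}]\label{thm:Huang}
The category $\cC$ is braided monoidal with unit $V$, and has the following properties.
\begin{enumerate}
\item For $M,N\in\cC$ there is an intertwining operator $\Y_{M,N}$ of type $\binom{M\boxtimes N}{M\ N}$ whose coefficients span $M\boxtimes N$. Every intertwining operator of type $\binom{X}{M\,N}$, for any module $X$, factors uniquely through it.
\item The operators $\Y_{M,N}$ are natural in $M$ and $N$. The left unit isomorphism takes $\Y_{V,M}(v,x)m$ to $Y(v,x)m$.
\item Nahm's inequality $d(M\boxtimes N)\le d(M)\,d(N)$ holds.
\end{enumerate}
\end{theorem}

In particular, a tensor product of surjections is surjective. As usual we suppress the associativity and unit isomorphisms.

\begin{lemma}\label{lem:pairing}
Let $M$ be a module and $0\ne m\in M$.
\begin{enumerate}
\item The intertwining operator $\Y_M(m,x)v=e^{xL(-1)}Y(v,-x)m$ of type $\binom{M}{M\,V}$ satisfies $\Y_M(m,x)v\neq0$ for all $v\ne0$.
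\item There is an intertwining operator $\cE_M$ of type $\binom{V}{M'\,M}$, independent of $m$, such that $\cE_M(m',1)m\ne0$ for some $m'\in M'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $\{v\mid Y(v,x)m=0\}$ is an ideal of $V$ \cite[Proposition 4.5.11]{LL}, and it does not contain $\vac$.

(2) Apply the adjoint and then the skew-symmetry construction of \cite{HLZ2} to $\Y_M$. The result $\cE_M$ has type $\binom{V'}{M'\,M}$ and satisfies
\[
\langle \cE_M(m',1)m,\vac\rangle=\langle m',e^{-L(-1)}e^{-L(1)}e^{-\pi iL(0)}m\rangle .
\]
The right side is non-zero for some $m'$. Now identify $V'$ with $V$.
\end{proof}

For $v\in V$, a rational function $f$ and a point $a$, put
\[
v(f)_a=\Res_x f(a+x)Y(v,x),\qquad v(f)_\infty=\sum_n f_nv_n .
\]
Here $f(a+x)$ is expanded in increasing powers of $x$, and $\sum_n f_nt^n$ is the expansion of $f(t)$ at infinity. Let $R=\C[s^{\pm1},(s-1)^{-1}]$. For modules $P,Q$ and $g\in R$, define an operator on $P\otimes Q$ by
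\[
v(g)=v(g)_1\otimes1+1\otimes v(g)_0 .
\]
We call $\lambda\in(P\otimes Q)^*$ \emph{smooth} if for each $v\in V$ there is an $N$ such that $\lambda\circ v(g)=0$ whenever $g=O(s^{-N})$ at infinity. For smooth $\lambda$, the functional $\lambda\circ v(g)$ can be computed term by term from the expansion of $g$ at infinity. This is the $P(1)$-compatibility condition of Huang, Lepowsky and Zhang.

\begin{theorem}[{\cite[Section 5.2]{HLZ4}}]\label{thm:HLZ}
The smooth functionals form a weak $V$-module. Its vertex operators are given by the formula for a contragredient module, with $v(s^n)$ in place of $v_n$. In particular, $L(0)\lambda=\lambda\circ\omega(s)$. If a submodule $\Lambda$ is a grading-restricted generalized module, then there is an intertwining operator $\Y$ of type $\binom{\Lambda'}{P\,Q}$ with
\[
\langle\Y(p,1)q,\lambda\rangle=\lambda(p\otimes q)\qquad(\lambda\in\Lambda).
\]
\end{theorem}

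\section{Non-vanishing of fusion products}

In this section we prove the following statement.

\begin{theorem}\label{thm:nonvanishing}
Let $P,Q\in\cC$, and let $p\in P$ and $q\in Q$ be non-zero homogeneous vectors. Then $\Y_{P,Q}(p,x)q\ne0$.
\end{theorem}

We place $P$ at $z$, $Q$ at $0$, $Q'$ at $1$ and $P'$ at $\infty$. Lemma \ref{lem:pairing} gives a non-zero correlation function, as a formal series at $z=\infty$. From it we extract an intertwining operator at $z=0$. The argument is algebraic and does not use convergence.

\subsection{A four-point function}
For $p'\in P'$, $q'\in Q'$ and homogeneous $p\in P$, $q\in Q$, set
\[
G(p',q';p\otimes q)=z^{|p|+|q|}\,\big\langle p',\Y_P(p,z)\,\cE_Q(q',1)q\big\rangle .
\]
If $p'$ is homogeneous, the component of $\cE_Q(q',1)q$ of weight $j$ contributes a multiple of $z^{|p'|+|q|-j}$. So $G$ takes values in the field $\C((z^{-1}))$, and different $j$ cannot cancel. By Lemma \ref{lem:pairing},
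\begin{equation}\label{eq:nonzero}
p,q\ne0\quad\Longrightarrow\quad G(p',q';p\otimes q)\ne0\ \text{ for some }p',q'.
\end{equation}
We regard $\C(z)$ as a subfield of $\C((z^{-1}))$ and extend $G$ linearly over $\C(z)$.

Let $v\in V_{(\Delta)}$, $g\in R\otimes\C(z)$ and $f(t)=g(t/z)$. For $\xi\in P\otimes Q$ we have
\begin{equation}\label{eq:Ward}
G\big(p',q';v(g)\xi\big)=z^{\Delta-1}\Big(G\big(p'\circ v(f)_\infty,q';\xi\big)-G\big(p',v(f)_1q';\xi\big)\Big).
\end{equation}
Indeed, by the Jacobi identity, the action of $v(f)$ at $\infty$ on $\langle p',\Y_P(p,z)\cE_Q(q',1)q\rangle$ equals the sum of its actions at $z$, $1$ and $0$. This holds directly for $f=t^n$, $(t-1)^{-n}$ and $(t-z)^{-n}$, and in general by partial fractions. The factor $z^{|p|+|q|}$ converts $v(f)_z$ and $v(f)_0$ into $z^{1-\Delta}v(g)_1$ and $z^{1-\Delta}v(g)_0$, which gives \eqref{eq:Ward}.

Put $\theta=z\frac{d}{dz}$ and
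\[
D(p\otimes q)=L(-1)p\otimes q+(|p|+|q|)\,p\otimes q .
\]
The $L(-1)$-derivative property gives
\begin{equation}\label{eq:derivative}
\theta\, G(p',q';\xi)=G(p',q';D\xi).
\end{equation}

\subsection{Lattices at $z=0$}
Let $\cO\subset\C(z)$ be the ring of rational functions that are regular at $z=0$. Let $\cL_n\subset\C((z^{-1}))$ be the $\cO$-span of all $G(p',q';\xi)$ with $p',q'$ of level at most $n$. By \eqref{eq:derivative}, $\theta$ preserves $z^k\cL_n$ for every $k$.

Let $\Omega$ be the space of $\lambda\in(P\otimes Q)^*$ such that $\lambda\circ v(g_0)=0$ for all $v\in V_+$ and $g_0\in\{s^{-1},(s-1)^{-1}\}$. Choose graded complements $P_0$ and $Q_0$ of $C_1(P)$ and $C_1(Q)$. The vector $v(g_0)(p\otimes q)$ equals $p\otimes v_{-1}q$ or $v_{-1}p\otimes q$, plus terms of smaller total level. Hence an element of $\Omega$ is determined by its restriction to $P_0\otimes Q_0$, and $\dim\Omega<\infty$.

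\begin{lemma}\label{lem:lattice}
Each $\cL_n$ is a finitely generated $\cO$-module. There is a finite set $\Sigma\subset\C$ such that, for all $n$ and $k$, the eigenvalues of $\theta$ on $\cL_n/z^k\cL_n$ lie in $\Sigma+\Z_{\ge0}$.
\end{lemma}

\begin{proof}
Let $v\in V_{(\Delta)}$ with $\Delta\ge1$, and let $g_0\in\{s^{-1},(s-1)^{-1}\}$. Apply \eqref{eq:Ward} to $g=(1-zs)^{\Delta-1}g_0$. Then
\[
f(t)=\frac{z(1-t)^{\Delta-1}}{t}\qquad\text{or}\qquad f(t)=\frac{z(1-t)^{\Delta-1}}{t-z}.
\]
This function vanishes to order $\Delta-1$ at $t=1$ and is $O(t^{\Delta-2})$ at infinity. Its expansion coefficients at both points lie in $z\cO$. Hence $v(f)_1$ does not raise the level of $q'$, and composing with $v(f)_\infty$ does not raise the level of $p'$. For $p',q'$ of level at most $n$ we obtain
\begin{equation}\label{eq:reduce}
G(p',q';v(g)\xi)\in\sum_{|p''|,|q''|\le n}z\,\cO\,G(p'',q'';\xi).
\end{equation}

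The vector $v(g)(p\otimes q)$ equals $p\otimes v_{-1}q$ or $(1-z)^{\Delta-1}v_{-1}p\otimes q$, plus terms of smaller total level with coefficients in $\C[z]$. Since $1-z$ is a unit of $\cO$, induction on the total level shows that $\cL_n$ is spanned by the $G(p',q';\xi)$ with $\xi\in P_0\otimes Q_0$. This proves the first claim.

As $g-g_0\in zR[z]$, formula \eqref{eq:reduce} also gives
\begin{equation}\label{eq:modz}
G(p',q';v(g_0)\xi)\in z\cL_n .
\end{equation}
Let $\Sigma$ be the set of $\alpha\in\C$ such that $\lambda\circ D=\alpha\lambda$ for some non-zero $\lambda\in\Omega$. It is finite because $\dim\Omega<\infty$.

Suppose that $\alpha$ is an eigenvalue of $\theta$ on $\cL_n/z\cL_n$. Choose a non-zero functional $\mu$ on this space with $\mu\circ\theta=\alpha\mu$. Then $\lambda=\mu\circ G(p',q';\cdot)$ is non-zero for some $p',q'$ of level at most $n$. By \eqref{eq:modz} and \eqref{eq:derivative}, $\lambda\in\Omega$ and $\lambda\circ D=\alpha\lambda$. Thus $\alpha\in\Sigma$. Finally, multiplication by $z^j$ identifies $\cL_n/z\cL_n$ with $z^j\cL_n/z^{j+1}\cL_n$ and shifts the eigenvalues of $\theta$ by $j$.
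\end{proof}

\subsection{Proof of Theorem \ref{thm:nonvanishing}}
Let $\cL$ be the $\C(z)$-span of all the $\cL_n$. Call a $\C$-linear functional $\mu$ on $\cL$ \emph{continuous} if for each $n$ it vanishes on $z^k\cL_n$ for some $k$. Let $\Lambda\subset(P\otimes Q)^*$ be the span of the functionals
\[
\lambda=\mu\circ G(p',q';\cdot),\qquad \mu\text{ continuous}.
\]
Composing $\mu$ with multiplication by a rational function preserves continuity. So, by \eqref{eq:Ward}, $\Lambda$ is stable under $\lambda\mapsto\lambda\circ v(g)$ for $g\in R$. In Steps 1 and 2, fix $\lambda$ as above, with $p',q'$ of level at most $n$.

\emph{Step 1: $\lambda$ is smooth.} Let $v\in V_{(\Delta)}$, $g=O(s^{-N})$ and $f(t)=g(t/z)$. For large $N$ we have $p'\circ v(f)_\infty=0$. The Taylor coefficients of $f$ at $t=1$ lie in $z^N\cO$. Hence \eqref{eq:Ward} gives
\[
G(p',q';v(g)\xi)\in z^{N+\Delta-1}\cL_{n+\Delta},
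\]
and $\mu$ vanishes on this space for large $N$. By Theorem \ref{thm:HLZ}, $\Lambda$ is a weak $V$-module.

\emph{Step 2: $\Lambda$ is graded and lower bounded.} Choose $k$ with $\mu(z^k\cL_n)=0$, and let $\chi$ be the characteristic polynomial of $\theta$ on $\cL_n/z^k\cL_n$. By \eqref{eq:derivative}, $\lambda\circ\chi(D)=0$.

Write $\omega(s)=D+T$. Then $T=T_P\otimes1+1\otimes T_Q$, where $T_Pp=L(0)p-|p|\,p$ and $T_Q$ is defined in the same way. These are endomorphisms of finitely generated modules. So $T$ commutes with $D$ and satisfies a polynomial equation.

By Lemma \ref{lem:lattice}, $\lambda$ is therefore a sum of generalized $L(0)$-eigenvectors whose eigenvalues lie in $\Sigma+\operatorname{spec}(T)+\Z_{\ge0}$. The finite set $\Sigma+\operatorname{spec}(T)$ does not depend on $\lambda$.

\emph{Step 3: the weight spaces of $\Lambda$ are finite-dimensional.} For homogeneous $v\in V_+$ and $i<0$, the map $\lambda\mapsto\lambda\circ v(s^i)$ lowers weights by $\wt v-i-1>0$. By Step 2, it vanishes on $\Lambda_{[h]}$ for all but finitely many pairs $(\wt v,i)$. By smoothness, the common kernel of these maps lies in $\Omega$. Induction on $h$ within each coset of $\Z$ gives $\dim\Lambda_{[h]}<\infty$.

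\emph{Step 4: conclusion.} Choose $p',q'$ as in \eqref{eq:nonzero}, and a $\C(z)$-linear map $\varphi:\cL\to\C(z)$ that is non-zero on $G(p',q';p\otimes q)$. Let $\mu$ be $\varphi$ followed by the extraction of a Laurent coefficient at $z=0$. It is continuous because each $\cL_n$ is finitely generated. For a suitable coefficient we get $\lambda\in\Lambda$ with $\lambda(p\otimes q)\ne0$.

Theorem \ref{thm:HLZ} now gives an intertwining operator of type $\binom{\Lambda'}{P\,Q}$ that is non-zero on $p\otimes q$. It factors through $\Y_{P,Q}$. \qed

\section{Finite length}

\subsection{Two lemmas on group actions}

\begin{lemma}\label{lem:Nakayama}
Let a group $B$ act on $W\in\cC$ by module automorphisms. If $E_1,\dots,E_r$ are pairwise non-isomorphic simple $B$-modules, each a subquotient of a weight space of $W$, then $\sum_a\dim E_a\le d(W)$.
\end{lemma}

\begin{proof}
The space $C_1(W)_{[h]}$ is a finite sum of images of $B$-module maps $v_{-1}:W_{[h-j]}\to W_{[h]}$ with $j\ge1$. By induction on $h$ within each coset of $\Z$, every composition factor of the $B$-module $W_{[h]}$ is a composition factor of $W/C_1(W)$.
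\end{proof}

\begin{lemma}\label{lem:induced}
Let a group $B$ act transitively on a finite set $I$. Let $H$ be the stabilizer of a point, and let $\rho$ be the number of $H$-orbits on $I$. Let $L$ be a finite-dimensional simple $\C[H]$-module. Then the pairwise non-isomorphic composition factors $E_a$ of $\Ind_H^BL$ satisfy
\[
\sum_a\dim E_a\ge |I|/\sqrt\rho .
\]
\end{lemma}

\begin{proof}
Let $B_0\subset H$ be the kernel of the action on $I$. By Clifford's theorem, $L$ and its conjugates are semisimple over $B_0$, and hence so is $\Ind_H^BL$. Since $B_0$ has finite index, averaging shows that $\Ind_H^BL$ is semisimple over $B$. Write it as $\bigoplus_aE_a^{\oplus m_a}$.

We have $\Ind_H^BL=\bigoplus_{i\in I}L_i$ with $\dim L_i=\dim L$. An $H$-map from $L$ to this sum is determined by its components at one point of each $H$-orbit. Frobenius reciprocity gives
\[
\sum_am_a^2=\dim\Hom_H(L,\Ind_H^BL)\le\rho\,(\dim L)^2 .
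\]
Therefore
\[
|I|\dim L=\sum_am_a\dim E_a\le\sqrt\rho\,\dim L\sum_a\dim E_a.\qedhere
\]
\end{proof}

\subsection{The length bound}

\begin{theorem}\label{thm:length}
Every $M\in\cC$ has finite length, and $\len M\le d(M)$.
\end{theorem}

\begin{proof}
Let $M=M_1\supsetneq M_2\supsetneq\dots\supsetneq M_{\ell+1}=0$ be a chain of submodules with $\ell\ge1$. We must show that $\ell\le d(M)$. The $M_i$ are not known to lie in $\cC$, but the quotients $Q_i=M/M_{i+1}$ do. Let $\pi_i:M\to Q_i$ be the projections, and choose homogeneous vectors $m_i\in M_i\setminus M_{i+1}$. Then
\begin{equation}\label{eq:triangular}
\pi_i(m_i)\ne0,\qquad \pi_j(m_i)=0\quad\text{for }j<i.
\end{equation}

Fix $k\ge1$ and put $n=k\ell$ and $W=M^{\boxtimes n}$. Let $I$ be the set of words $\bi=(i_1,\dots,i_n)$ in which each of the letters $1,\dots,\ell$ occurs $k$ times. Put
\[
Q_\bi=Q_{i_1}\boxtimes(Q_{i_2}\boxtimes(\cdots\boxtimes Q_{i_n})),\qquad \pi_\bi=\pi_{i_1}\boxtimes\dots\boxtimes\pi_{i_n}:W\to Q_\bi .
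\]
The braid group $B_n$ acts by module automorphisms on $W$ and on $\bigoplus_{\bi\in I}Q_\bi$. It permutes the summands of the latter transitively. By naturality of the braiding, the map
\[
\pi=(\pi_\bi)_{\bi\in I}:W\longrightarrow\bigoplus_{\bi\in I}Q_\bi
\]
is $B_n$-equivariant.

Fix $\bi\in I$. We define homogeneous vectors $w_a\in M^{\boxtimes(n-a+1)}$ by descending induction on $a$, starting from $w_n=m_{i_n}$. Let $w_a$ be a coefficient of
\[
\Y_{M,M^{\boxtimes(n-a)}}(m_{i_a},x)\,w_{a+1}
\]
whose image in $Q_{i_a}\boxtimes\dots\boxtimes Q_{i_n}$ is non-zero. Such a coefficient exists by Theorem \ref{thm:nonvanishing} and \eqref{eq:triangular}.

The vector $w=w_1$ satisfies $\pi_\bi(w)\neq0$. If $\bj\in I$ is different from $\bi$, then $j_a<i_a$ for some $a$, because the two words have the same sum. So $\pi_\bj(w)=0$ by \eqref{eq:triangular}. Thus $\pi(w)$ is a non-zero vector of the single summand $Q_\bi$.

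Let $H\subset B_n$ be the stabilizer of $\bi$. Choose a simple $H$-submodule $L$ of the finite-dimensional space $\C[H]\pi(w)\subset Q_\bi$. The translates of $L$ by coset representatives lie in distinct summands, so $L$ generates a copy of $\Ind_H^{B_n}L$. This copy is a subquotient of the weight space of $W$ that contains $w$.

The $H$-orbit of a word $\bj$ is determined by the $\ell^2$ numbers $\#\{a\mid i_a=b,\ j_a=c\}$, where $1\le b,c\le\ell$. So there are at most $(k+1)^{\ell^2}$ orbits. Lemmas \ref{lem:induced} and \ref{lem:Nakayama}, together with Nahm's inequality, give
\[
\frac{|I|}{(k+1)^{\ell^2/2}}\le d(W)\le d(M)^n .
\]
Now $|I|=n!/(k!)^\ell$ is the largest of at most $(n+1)^\ell$ multinomial coefficients whose sum is $\ell^n$. Hence $|I|\ge\ell^n/(n+1)^\ell$. Taking $n$-th roots and letting $k\to\infty$, we obtain $\ell\le d(M)$.
\end{proof}

\begin{corollary}
For $M,N\in\cC$ we have
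\[
\dim\Hom(M,N)\le d(M)d(N),\qquad \len M^{\boxtimes n}\le d(M)^n .
\]
If all irreducible ordinary $V$-modules are $C_1$-cofinite, then a module is $C_1$-cofinite if and only if it has finite length.
\end{corollary}

\begin{proof}
The dimension of $\Hom(M,N)$ is at most the product of the lengths. The other claims follow from Theorem \ref{thm:length}, Nahm's inequality and closure of $\cC$ under extensions.
\end{proof}

\begin{remark}\upshape
Simplicity of $V$ cannot be dropped. Consider the universal $W(2,2)$ vertex operator algebra in which the central charge $c_W$ is zero. It has $d=1$, but the powers of the ideal generated by the field $W$ form an infinite descending chain.
\end{remark}

\section{Submodules and rigidity}

\subsection{Kernels}

\begin{proposition}\label{prop:kernel}
Let $\pi:M\to S$ be a surjection in $\cC$. If $S'\in\cC$, then $\ker\pi\in\cC$.
\end{proposition}

\begin{proof}
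We may assume $S\ne0$. We construct a morphism of $\cC$ whose image is $\ker\pi$.

The operator $\cE_S$ induces a morphism $e:S'\boxtimes S\to V$. By Lemma \ref{lem:pairing}(2), for every morphism $\phi:X\to S$ in $\cC$,
\begin{equation}\label{eq:nondeg}
e\circ(1_{S'}\boxtimes\phi)=0\quad\Longrightarrow\quad\phi=0 .
\end{equation}
Put $X_n=(S')^{\boxtimes n}\boxtimes S^{\boxtimes n}$. Define $e_n:X_n\to V$ by $e_1=e$ and $e_{n+1}=e\circ(1_{S'}\boxtimes e_n\boxtimes1_S)$. For $b\in\C[B_n]$, acting on $S^{\boxtimes n}$, put
\[
\langle b\rangle=e_n\circ(1\boxtimes b)\in\Hom(X_n,V).
\]
A non-zero morphism $X_n\to V$ is surjective, so it induces a non-zero map on the quotients by $C_1$. Hence
\begin{equation}\label{eq:growth}
\dim\Hom(X_n,V)\le d(V)\big(d(S)d(S')\big)^n .
\end{equation}

Let $B_n\subset B_{n+1}$ act on the first $n$ strands. For $1\le j\le n+1$, choose $\tau_j\in B_{n+1}$ that takes the strand starting at position $j$ to position $n+1$. Define sets of braids by
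\[
T_1=\{1\},\qquad T_{n+1}=\{u\tau_j\mid u\in T_n,\ 1\le j\le n+1\}.
\]
Then $T_n$ maps bijectively onto the symmetric group, so $|T_n|=n!$. By \eqref{eq:growth} there is a least $n\ge1$ such that the morphisms $\langle t\rangle$, $t\in T_{n+1}$, are linearly dependent.

Write a non-trivial relation as $\langle\sum_jf_j\tau_j\rangle=0$, where each $f_j$ lies in the span of $T_n$. Choose $j$ with $f_j\neq0$. By minimality of $n$, and since $e\ne0$, we have $\langle f_j\rangle\ne0$. Multiplying the relation on the right by $\tau_j^{-1}$, we obtain an element
\[
b=f+\sum_ic_i\beta_i\in\C[B_{n+1}],\qquad \langle b\rangle=0 .
\]
Here $f=f_j\in\C[B_n]$ satisfies $\langle f\rangle\ne0$, the $c_i$ are scalars, and each braid $\beta_i$ takes the last strand to one of the first $n$ positions.

Now let $b$ act on $M^{\boxtimes(n+1)}$, and define
\[
\Theta=(e_n\boxtimes1_M)\circ(1\boxtimes\pi^{\boxtimes n}\boxtimes1_M)\circ(1\boxtimes b):\ (S')^{\boxtimes n}\boxtimes M^{\boxtimes(n+1)}\longrightarrow M .
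\]

We first show that the image of $\Theta$ lies in $\ker\pi$. By naturality,
\[
\pi\circ\Theta=\phi\circ(1\boxtimes\pi^{\boxtimes(n+1)}),\qquad\text{where}\quad\phi=(e_n\boxtimes1_S)\circ(1\boxtimes b).
\]
We have $e\circ(1_{S'}\boxtimes\phi)=\langle b\rangle=0$. So $\phi=0$ by \eqref{eq:nondeg}.

For the reverse inclusion, put $A=(S')^{\boxtimes n}\boxtimes M^{\boxtimes n}$ and view $\Theta$ as a morphism $A\boxtimes M\to M$. Let $m\in\ker\pi$. In the term of $\Theta$ coming from $\beta_i$, the map $\pi$ is applied to the strand that starts in the last position. So this term factors through $1_A\boxtimes\pi$, and it annihilates $\Y_{A,M}(a,x)m$ for all $a\in A$.

The term coming from $f$ is $\epsilon\boxtimes1_M$, where
\[
\epsilon=\langle f\rangle\circ(1\boxtimes\pi^{\boxtimes n}):A\to V .
\]
This morphism is surjective, since $\langle f\rangle\ne0$ and $V$ is simple. Choose $a\in A$ with $\epsilon(a)=\vac$. Then
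\[
\Theta\big(\Y_{A,M}(a,x)m\big)=Y(\vac,x)m=m .
\]
Thus $\ker\pi$ is the image of $\Theta$, a quotient of an object of $\cC$.
\end{proof}

\subsection{Rigidity}
We use the following result of McRae.

\begin{theorem}[\cite{Mc2}]\label{thm:McRae}
Let $V$ be a simple self-contragredient vertex operator algebra. If $\cC$ is closed under contragredients, then it is a locally finite abelian ribbon category, with duals given by contragredients.
\end{theorem}

\begin{theorem}\label{thm:main}
The following conditions are equivalent.
\begin{enumerate}
\item The contragredient of every simple object of $\cC$ is $C_1$-cofinite.
\item The category $\cC$ is closed under contragredients.
\item The category $\cC$ is rigid.
\end{enumerate}
If they hold, then $\cC$ is the category of finite length modules whose composition factors are $C_1$-cofinite. It is closed under submodules, and it is a locally finite abelian ribbon category.
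\end{theorem}

\begin{proof}
Assume (1), and let $0\ne M\in\cC$. By Theorem \ref{thm:length}, $M$ has finite length, so it has a simple quotient $S$. Then $S\in\cC$, and $S'\in\cC$ by (1). By Proposition \ref{prop:kernel}, the kernel of $M\to S$ lies in $\cC$. Induction on the length shows that all composition factors of $M$ lie in $\cC$.

Since $\cC$ is closed under extensions, it is the category described in the statement. In particular, it is closed under submodules. The composition factors of $M'$ are the contragredients of those of $M$, so $M'\in\cC$. This proves (2). Theorem \ref{thm:McRae} shows that (2) implies (3), and gives the ribbon structure.

Finally, assume (3). Let $S\in\cC$ be simple, with dual $S^*\in\cC$. The evaluation morphism is a non-zero intertwining operator of type $\binom{V'}{S^*\,S}$. Its adjoint has type $\binom{S'}{S^*\,V}$, and therefore gives a non-zero module map $S^*\to S'$. As $S'$ is simple, this map is surjective, so $S'\in\cC$.
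\end{proof}

\section{Applications to $W$-algebras}

\subsection{A criterion in Zhu's algebra}
A simple module $S$ is determined by the annihilator $I_S$ of its top level in Zhu's algebra $A(V)$ \cite{Z}. This is a primitive ideal of finite codimension. The map $v\mapsto e^{L(1)}(-1)^{L(0)}v$ induces an anti-involution $\iota$ of $A(V)$, and $I_{S'}=\iota(I_S)$.

\begin{lemma}\label{lem:criterion}
Suppose that for every primitive ideal $I\subset A(V)$ of finite codimension there is an automorphism $\sigma$ of $V$ with $\iota(I)=\sigma(I)$. Then the conditions of Theorem \ref{thm:main} hold.
\end{lemma}

\begin{proof}
For a simple module $S$, the module $S'$ is isomorphic to a twist of $S$ by an automorphism of $V$. Twisting does not change the subspace $C_1(S)$.
\end{proof}

\begin{corollary}
Suppose that $A(V)$ is commutative and generated by quasi-primary vectors of even weight. Then $\cC$ is an abelian ribbon category of finite length modules.
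\end{corollary}

\begin{proof}
In this case $\iota$ is the identity.
\end{proof}

This applies to the simple Virasoro algebras, to $M(1)^+$, and to the simple $W(2,2)$ vertex operator algebra of \cite{APRY}, whose Zhu algebra is $\C[[\omega],[W]]$, the polynomial ring on the classes of the two generators. So the abelian and rigid structure in these cases can be obtained without any information on Verma modules.

\subsection{Simple affine $W$-algebras}
Let $\g$ be a finite-dimensional simple Lie algebra and let $k\ne-h^\vee$. Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple in $\g$ such that $\operatorname{ad}h$ has even eigenvalues; we allow $f=0$. Write $\g=\bigoplus_{j\in\Z}\g_j$ for the grading by $\operatorname{ad}(h/2)$.

The universal $W$-algebra $\W^k(\g,f)$ is the zeroth cohomology of the BRST complex $C^k=V^k(\g)\otimes\mathcal F$, where $\mathcal F$ is the ghost system of $\g_{>0}$ \cite{KRW}. Its conformal vector is represented by the sum of a conformal vector of $\mathcal F$ and one of $V^k(\g)$. For the latter, the current of $a\in\g_j$ has weight $1-j$. The simple quotient $\W_k(\g,f)$ is $\Z_{\ge0}$-graded and self-contragredient (see \cite{AvE}). Every automorphism of $\g$ that fixes the triple acts on $C^k$, on $\W^k(\g,f)$ and on $\W_k(\g,f)$.

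We need three known facts.
\begin{enumerate}
\item[(a)] The Zhu algebra of $C^k$ is $U(\g)\otimes\mathcal Cl$, where $\mathcal Cl$ is a Clifford algebra. Sending a cocycle to its class identifies $A(\W^k(\g,f))$ with the finite $W$-algebra $U(\g,f)=H^0(U(\g)\otimes\mathcal Cl)$ \cite{DSK,A2}.
\item[(b)] For a two-sided ideal $J\subset U(\g)$, let $J_\dagger$ be the image of $H^0(J\otimes\mathcal Cl)$ in $U(\g,f)$. Let $I\subset U(\g,f)$ be a primitive ideal of finite codimension. Then there is a primitive ideal $J\subset U(\g)$ with $J_\dagger\subset I$, such that the primitive ideals containing $J_\dagger$ form a single orbit under the centralizer $\Gamma$ of the triple in the adjoint group. This is due to Losev \cite{Lo1,Lo2}; for the formulation by BRST cohomology see \cite{A2,AvE}.
\item[(c)] Every primitive ideal of $U(\g)$ is the annihilator of a simple highest weight module \cite{Du}. Such a module has a non-degenerate contravariant form, so the Chevalley anti-involution fixes every primitive ideal.
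\end{enumerate}

\begin{theorem}\label{thm:W}
Let $f\in\g$ be an even nilpotent element and let $k\ne-h^\vee$. Then the $C_1$-cofinite $\W_k(\g,f)$-modules are exactly the finite length modules with $C_1$-cofinite composition factors. They form a locally finite abelian ribbon category, with duals given by contragredients.
\end{theorem}

\begin{proof}
We verify the hypothesis of Lemma \ref{lem:criterion}. For principal $f$, the anti-involution $\iota$ was computed on the BRST complex in \cite[Lemma 5.5.1]{A1}, and we proceed in the same way.

The differential annihilates the conformal vector of $C^k$, so it commutes with $e^{L(1)}(-1)^{L(0)}$. By (a), $\iota$ is therefore induced by a chain map of $U(\g)\otimes\mathcal Cl$. Since $L(0)$ and $L(1)$ are sums of operators on the two factors, this chain map has the form $\iota_1\otimes\iota_2$.

The map $\iota_1$ is an anti-automorphism of $U(\g)$ that sends $a\in\g_j$ to $-(-1)^ja$ plus a constant. The constants vanish because $\g=[\g,\g]$. Hence $\iota_1$ is the antipode composed with the inner automorphism $\exp(\pi i\operatorname{ad}(h/2))$.

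Choose a Chevalley involution of $\g$ that acts by $-1$ on a Cartan subalgebra containing $h$. It takes $(e,h,f)$ to a triple with neutral element $-h$. The triple $(f,-h,e)$ has the same neutral element and is conjugate to $(e,h,f)$. Triples with the same neutral element are conjugate. So, after composing the involution with an inner automorphism, we obtain an automorphism $\sigma$ of $\g$ that fixes $(e,h,f)$.

The map $\iota_1\sigma$ is the Chevalley anti-involution composed with an inner automorphism. By (c) it fixes every primitive ideal $J\subset U(\g)$. Hence the anti-automorphism $\iota\sigma$ of $U(\g,f)$ fixes $J_\dagger$, and permutes the primitive ideals that contain it.

Now let $I\subset U(\g,f)$ be a primitive ideal of finite codimension. Applying (b) to $\sigma^{-1}(I)$, we find $\gamma\in\Gamma$ with
\[
\iota(I)=\iota\sigma\big(\sigma^{-1}(I)\big)=\gamma\sigma^{-1}(I).
\]
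The automorphism $\gamma\sigma^{-1}$ acts on $\W_k(\g,f)$, whose Zhu algebra is a quotient of $U(\g,f)$. So Lemma \ref{lem:criterion} applies, and Theorem \ref{thm:main} gives the result.
\end{proof}

Principal and distinguished nilpotent elements are even. For $f=0$, a module is $C_1$-cofinite exactly when it is finitely generated.

\begin{corollary}
At every non-critical level, the $C_1$-cofinite modules of the simple principal $W$-algebra of $\g$ form a rigid braided tensor category. So do the finitely generated grading-restricted generalized modules of the simple affine vertex operator algebra $L_k(\g)$.
\end{corollary}

\begin{remark}\upshape
For $L_k(\g)$ with $k+h^\vee\notin\mathbb Q_{\ge0}$ this is proved in \cite{Mc2}, where the case $k+h^\vee\in\mathbb Q_{>0}$ is also announced.
\end{remark}

\end{document}
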